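\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Qp}{\Q_p}
\newcommand{\Zp}{\Z_p}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\Zpbar}{\overline{\Z}_p}
\renewcommand{\O}{\mathcal O}
\newcommand{\T}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\Tbar}{\overline T}
\newcommand{\Ian}{I^{\mathrm{an}}}
\newcommand{\Ialg}{I^{\mathrm{alg}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fit}{Fitt}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\chr}{char}

\theoremstyle{plain}
\newtheorem*{theoremA}{Theorem A}
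\newtheorem*{corB}{Corollary B}
\newtheorem*{corC}{Corollary C}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsubsection]{Remark}

\begin{document}

\title{Denominators of $L$-values and Fitting ideals for modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach to a newform and an abelian number field an ideal defined by critical $L$-values alone: the equivariant $L$-value multiplied by its module of denominators. At any odd prime where the form is residually irreducible, we prove that this ideal annihilates the dual Selmer group and, under an explicit local condition, lies in its Fitting ideal. Over the cyclotomic tower this gives the Mazur--Tate conjecture in every weight and level, with no constant and no large image hypothesis, outside one residual type at $p$. Under mild further conditions, we show that Kato's main conjecture turns the inclusion into an equality, and that it implies Kurihara's conjecture for supersingular elliptic curves.
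\end{abstract}

\maketitle

\section{Introduction}

Let $f=\sum a_rq^r$ be a newform of weight $k\geq2$ and level $N$, let $p$ be an odd prime, and identify $\C$ with $\Qpbar$. Fix $j$ with $0\leq j\leq k-2$. The modular symbols of $f$ give rise to Mazur--Tate elements $\theta_{p^n}$, which interpolate the values $L(f,\chi,j+1)$ divided by the cohomological periods of $f$. Following Mazur and Tate \cite{MT}, Emerton, Pollack and Weston conjecture that $\theta_{p^n}$ lies in the Fitting ideal of a dual Selmer group over $\Q(\mu_{p^n})$ \cite[Conjecture 10.1.2]{EPW}. They prove this up to an unspecified constant, provided that $\rho_f$ has large image and is irreducible at $p$, and that the Euler factor at $p$ has no pole at $j+1$. Their constant reflects the difficulty of comparing the integral structure on modular symbols with the one on local Galois cohomology.

We show that this comparison is unnecessary, because the $L$-values themselves detect the local integral structure. This leads to a description of the whole Fitting ideal in which no period appears.

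Let $L/\Qp$ be a sufficiently large finite extension with integers $\O$, and let $V_f$ be the cohomological Galois representation of $f$. Put $V=V_f^*(-j)$, choose a stable lattice $T\subset V$ with reduction $\Tbar$, and set $A=V/T$. Let $K/\Q$ be finite abelian with group $G$, and let $\Sigma$ be the set of primes $\ell\neq p$ which ramify in $K$. Let $\Sel(K)\subset H^1(K,A)$ consist of the classes which lie in $H^1_f$ above $p$ and are unramified outside $\Sigma\cup\{p\}$. Write $X_K$ for its Pontryagin dual, with the contragredient action of $G$. For $K=\Q(\mu_{p^n})$ this is the module studied in \cite{EPW}.

Let $F/\Q$ be a finite abelian $p$-extension with group $\Delta_F$, unramified at $\Sigma$ and at the divisors of $N$, in which $p$ splits completely. Define $\Theta_F\in\C[G\times\Delta_F]$ by
$$
\chi\psi(\Theta_F)=L_{\Sigma,F}(f\otimes\chi\psi,\,j+1).
$$
Here $f\otimes\chi\psi$ is the twisted newform, and the subscript means that we omit the Euler factors at $\Sigma$ and at the primes ramified in $F$. We then set
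$$
\mathfrak D_K=\{x\in\C[G]: x\Theta_F\in\Zpbar[G\times\Delta_F]\text{ for all such }F\},
\qquad
\Ian_K=\mathfrak D_K\cdot\Theta_\Q .
$$
Thus $\Ian_K$ is an ideal of $\Zpbar[G]$. It is modelled on the Stickelberger ideal, with $\mathfrak D_K$ in the role of the annihilator of the roots of unity.

Our standing hypothesis is
\begin{equation}\tag{Res}\label{res}
\Tbar\text{ is an irreducible representation of }G_\Q.
\end{equation}
Let $G_p$ be the Sylow $p$-subgroup of the decomposition group of $G$ at $p$. We will also refer to the following conditions:
\begin{equation}\tag{Loc}\label{loc}
\parbox{0.8\textwidth}{for each character $\chi$ of $G$ of order prime to $p$, either $G_p=1$, or $H^2(\Qp,\Tbar\otimes\chi)=0$, or $G_p$ is cyclic and $H^0(\Qp,\Tbar\otimes\chi)=0$;}
\end{equation}
\begin{equation}\tag{No pole}\label{nopole}
\parbox{0.74\textwidth}{for each character $\chi$ of $G$, the Euler factor $L_p(f\otimes\chi,s)$ is finite at $s=j+1$;}
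\end{equation}
\begin{equation}\tag{MC}\label{mc}
\parbox{0.8\textwidth}{for each character $\chi$ of $G$ of order prime to $p$, Kato's main conjecture holds for $T\otimes\chi$ over the cyclotomic $\Zp$-extension $\Q_\infty$.}
\end{equation}
Condition \eqref{nopole} is automatic if $j+1\geq k/2$. Condition \eqref{mc} is spelled out in section~\ref{sec:kato}.

\subsection{Main results}

\begin{theoremA}
Assume \eqref{res}.
\begin{enumerate}
\item The ideal $\Ian_K$ annihilates $X_K\otimes\Zpbar$.
\item If \eqref{loc} holds, then $\Ian_K\subseteq\Fit_{\Zpbar[G]}(X_K\otimes\Zpbar)$.
\item If moreover no prime of $\Sigma$ divides $N$, and \eqref{nopole} and \eqref{mc} hold, then
$$\Ian_K=\Fit_{\Zpbar[G]}(X_K\otimes\Zpbar).$$
\end{enumerate}
\end{theoremA}

The integrality of modular symbols places $\theta_{p^n}$ in $\Ian_{\Q(\mu_{p^n})}$. Writing $\omega$ for the mod $p$ cyclotomic character, we obtain the following.

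\begin{corB}
Assume \eqref{res}, and assume that $\overline\rho_f|_{G_{\Qp}}$ is not of the form $\left(\begin{smallmatrix}\omega^i&*\\0&\omega^{i+1}\end{smallmatrix}\right)$ for any $i$. Then for all $n\geq0$ and all $j$,
$$
\theta_{p^n}\in\Fit\bigl(X_{\Q(\mu_{p^n})}\bigr).
$$
\end{corB}

Here $f$ may be ordinary or not, may have any level at $p$, may have CM, and its Euler factor may have a pole. In the excluded case $\theta_{p^n}$ still annihilates the dual Selmer group, but there is a genuine obstruction to its lying in the Fitting ideal (Remark~\ref{rmk:sharp}).

For elliptic curves, inclusions of this kind are due to Kim--Kurihara \cite{KK}, Kataoka \cite{Kataoka} and Bullach--Honnor \cite{BH}. In higher weight, Kim \cite{Kim} removed the constant at the central point when $p\nmid N$ and $k\leq p-1$, under further hypotheses. All of these results assume large image.

Part (3) of Theorem A is conditional on Kato's main conjecture, which is known in many cases (see for instance \cite{SU,BSTW,CLW}). Its proof also gives the supersingular case of Kurihara's conjecture \cite[Conjecture 0.3]{Kur}. In \cite{KK} this was obtained under additional hypotheses on the fine Selmer group. Let $\Q_n$ be the $n$-th layer of $\Q_\infty$, let $\theta_{\Q_n}$ be the modular element of an elliptic curve over it, and let $\nu$ be the norm map between successive group rings.

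\begin{corC}
Let $E/\Q$ have good supersingular reduction at an odd prime $p$ dividing none of its Tamagawa numbers. If Kato's main conjecture holds for $E$ over $\Q_\infty$, then for all $n\geq1$,
$$
\Fit\bigl(\Sel_{p^\infty}(E/\Q_n)^\vee\bigr)=\bigl(\theta_{\Q_n},\,\nu(\theta_{\Q_{n-1}})\bigr).
$$
\end{corC}

By \cite[Theorem 7.4]{Kob}, the hypothesis is known for $p\geq5$ if $E$ has CM \cite{PR} or is semistable \cite{BSTW}.

\subsection{Method of proof}
We use Kato's Euler system first in a weak way, one character of $G$ at a time and with $p$ inverted. At that level normalizations do not matter. For $x\in\mathfrak D_K$ we let $F$ vary and pass to a limit, and we find that
$$
x\Theta=h\cdot c(\delta)
$$
in a power series ring over $\O[G]$ with $p$ inverted. Here $\delta$ is a vector of minors of a global cohomology complex, and $c$ is a local functional cutting out $H^1_f$. In the spirit of Perrin-Riou and of \cite{EPW}, one should view $c(\delta)$ as an algebraic $\theta$-element.

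The main step is a form of Gauss's lemma (Proposition~\ref{prop:gauss}): for well chosen fields $F$, the integrality of $h\cdot c(\delta)$ forces that of the local object $h(0)c$. This is not formal, since $\O[G]$ is not normal. We let $F$ ramify at primes whose Frobenius is trivial, so that $c(\delta)$ vanishes to high order and the leading form of $h\cdot c(\delta)$ involves $h$ only through $h(0)$. We then show that the coefficients of the leading form of $c(\delta)$ recover the Pl\"ucker coordinates of the local condition.

Several ideas here come from earlier work. The limit is Taylor--Wiles patching, applied to Euler systems by Sweeting \cite{Swe} and close to the horizontal Iwasawa theory of Kriz--Nordentoft \cite{KN}. Primes with trivial Frobenius are used in deformation theory by Hamblen--Ramakrishna \cite{HR}, and our leading coefficients are analogues of Kurihara's numbers \cite{Kur2}. The two divisibilities for Euler systems that we need (Propositions~\ref{prop:rational} and~\ref{prop:equivariant}) are of a known kind; see \cite{BB,Rig} for equivariant statements and \cite{NoBig} for the removal of large image hypotheses. We prove them here because they follow from the same computation as Proposition~\ref{prop:gauss}.

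\subsection{Organization of the paper}
Part 1 concerns an arbitrary odd two-dimensional representation and makes no use of $L$-values. Part 2 defines an algebraic counterpart of $\Ian_K$, compares it with the Fitting ideal, and proves the results above.

\part{The tame theory}

\section{Towers}

\subsection{Notation and assumptions}
In this part $T$ is any odd representation of $G_\Q$ on a free $\O$-module of rank two, with $\Tbar$ absolutely irreducible. The field $K$ is either finite abelian over $\Q$, or the compositum of such a field with $\Q_\infty$. We fix a finite set of primes $S\ni p$ outside which $T$ and $K$ are unramified. The group $G_\Q$ acts on all group rings through the tautological character.

Let $(R,\m)$ be a local factor of $\O[[\Gal(K/\Q)]]$, with residue field $\mathbb F$. Its minimal primes correspond to characters $\chi$ of the torsion subgroup of $\Gal(K/\Q)$. Each quotient $R_\chi$ is $\O$ or $\O[[\Zp]]$, and $R[1/p]=\prod R_\chi[1/p]$.

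An \emph{auxiliary field} is a finite abelian $p$-extension $F/\Q$ unramified at $S$. For a representation $\mathbf T$ and a prime $\ell\neq p$ we put
$$
P_\ell=\det\bigl(1-\Frob_\ell\mid \mathbf T_{I_\ell}(-1)[1/p]\bigr),
$$
with $\Frob_\ell$ arithmetic. We use this for $\mathbf T=T\otimes R[\Delta_F]$ when $\ell$ is unramified in $KF$. We also use it for $T\otimes R_\chi[\Delta_F]$ when $\ell\in S$, and then write $P_{\ell,\chi}$. Set $P_\chi=\prod_{\ell\in S-\{p\}}P_{\ell,\chi}$.

An \emph{Euler family} is a collection $(\Xi_F)$ such that, for $F\subset F'$, the image of $\Xi_{F'}$ is $(\prod P_q)\Xi_F$, the product being over the primes ramified in $F'$ but not in $F$. The $\Xi_F$ may be elements of $R[\Delta_F]$. They may also be classes in $H^1(\Q,T\otimes R[\Delta_F])$, unramified outside $S$ and the conductor of $F$, and we then speak of an \emph{Euler system}. The same terms apply with $R_\chi$ in place of $R$.

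\begin{lemma}\label{lemma:tau}
There is $\tau\in G_\Q$ which fixes $\Q^{\mathrm{ab}}$ and all $p$-power roots of rational numbers, and which has no eigenvalue $1$ on $\Tbar$.
\end{lemma}

\begin{proof}
The image of $G_{\Q^{\mathrm{ab}}}$ in $\GL(\Tbar)$ is the commutator subgroup of the image of $G_\Q$. By absolute irreducibility it is not a $p$-group. So it contains a non-trivial element of order prime to $p$. This element has determinant $1$, and hence no eigenvalue $1$. Lift it to an element of $G_{\Q^{\mathrm{ab}}}$ of pro-order prime to $p$.
\end{proof}

\subsection{Passing to the limit}
A \emph{tower} of rank $r$ is a sequence $\T=(F_M)_{M\geq1}$ of auxiliary fields, with isomorphisms $\Delta_{F_M}\cong(\Z/p^M)^r$, such that the sets $Q_M$ of ramified primes all have the same size. The fields need not be nested. We order each $Q_M$, so that $q\in Q$ denotes a sequence of primes $(q_M)$. Put
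$$
\Lambda=R[[\Zp^r]],\qquad \Lambda_\chi=R_\chi[[\Zp^r]],\qquad \Lambda_M=(R/\m^M)[\Delta_{F_M}].
$$
Fix a non-principal ultrafilter, to which the words ``almost all $M$'' will refer. As $\Lambda$ is compact, a sequence of matrices of bounded size over the $\Lambda_M$ has a limit over $\Lambda$.

Represent $\mathrm R\Gamma(G_{S\cup Q_M},T\otimes\Lambda_M)$ and the local complexes at $v\in S\cup Q_M$ by minimal complexes of free modules. Their ranks are bounded. In the limit we obtain complexes of free $\Lambda$-modules and maps
$$
C=[\,C^1\xrightarrow{\ d\ }C^2\,],\qquad D_v=[\,D_v^0\to D_v^1\to D_v^2\,],\qquad \loc_v:C\to D_v .
$$
By the Euler characteristic formula, $C^1$ and $C^2$ have ranks $n+1$ and $n$ for some $n$. If $\mathcal M$ is a finite $\Lambda$-module, then $C\otimes\mathcal M$ computes $H^*(G_{S\cup Q_M},T\otimes\mathcal M)$ for almost all $M$, and likewise locally. Since $\Tbar$ is irreducible, $H^2(C)\to\bigoplus H^2(D_v)$ is onto. An Euler family has a limit $\Xi$, lying in $\Lambda$ or in $\ker d$.

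Let $\delta\in\ker d$ be the vector of signed maximal minors of $d$. Up to a unit it does not depend on the two-term complex representing $C$, and it commutes with base change. If $c\in(D_p^1)^*$ kills coboundaries and $y\in\ker d$, we abbreviate $c(\loc_py)$ to $c(y)$.

A \emph{point} is a continuous homomorphism $\eta:\Lambda\to\Bbbk$ to a local field, of either characteristic, which is non-trivial on $\Zp^r$. Write $T_\eta=T\otimes\Bbbk$. The cohomology of $C\otimes\Bbbk$ arises from that of finite Galois modules by an inverse limit and a localization, and both operations are exact. Hence local duality and the Poitou--Tate sequences hold for $T_\eta$. They hold in the same way with coefficients in $\Bbbk[t]/(t^e)$.

\subsection{Two basic towers}
Call $\T$ \emph{good} if the following two conditions hold.
\begin{itemize}
\item For $\ell\in S-\{p\}$, the limit of $\Frob_\ell$ in $\Zp^r$ is non-zero.
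\item For $v=p$ and for $v\in Q$, the module $H^2(D_v)[1/p]$ is supported in codimension at least two.
\end{itemize}
The module $H^2(D_v)$ is the module of $G_{\Q_v}$-coinvariants of $T(-1)\otimes\Lambda$. So for a good tower, $\bigoplus_vH^2(D_v)$ is torsion over $\Lambda_\chi[1/p]$, with characteristic ideal $(P_\chi)$.

By Kummer theory we can find $g\in G_\Q$, acting trivially on $\mu_{p^\infty}$, on $\Tbar$ and on $R/\m$, whose Kummer cocycle $\kappa_\ell(g)\in\Zp(1)$ is non-zero for every $\ell\in S-\{p\}$. We may further require either
$$
\text{(I)}\quad \kappa_p(g)=0\qquad\text{or}\qquad\text{(II)}\quad\kappa_p(g)\neq0.
$$
Choose a prime $q_M\notin S$ whose Frobenius agrees with $\tau g$ on $\Tbar$, on $R/\m$, on $\mu_{p^M}$, and on the $p^M$-th roots of the primes in $S$. Let $F_M$ be the field of degree $p^M$ and conductor $q_M$. In the resulting tower, $\Frob_\ell$ tends to $\kappa_\ell(g)$ for a suitable identification of $\Zp(1)$ with $\Zp$. We call it a \emph{basic tower} of type (I) or (II), and write $\Lambda=R[[X]]$.

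By the choice of $\tau$, the complex $D_q$ is acyclic and $P_q$ is a unit. Thus setting $X=0$ recovers $\mathrm R\Gamma(G_S,T\otimes R)$ from $C$, and recovers $\Xi_\Q$ from $\Xi$ up to a unit.

In type (I), $p$ splits in every $F_M$, and the tower is good if $H^2(\Qp,T\otimes R)[1/p]=0$. In type (II) the tower is good if $K\supset\Q_\infty$, because the decomposition group at $p$ then has open image in $\Gal(\Q_\infty/\Q)\times\Zp$.

\subsection{Enlarging a tower}
Let $\T$ be any tower. Let $\Omega_M^0$ be the field generated by $\mu_{p^{2M}}$ and the splitting fields of $T/p^M$ and $R/\m^M$. Let $\Omega_M^1$ be obtained from it by adjoining the $p^M$-th roots of all primes in $S\cup Q_M$, and put $\Omega_M=\Omega^1_MF_M$.

Complex conjugation acts by $-1$ on $\Gal(\Omega^1_M/\Omega^0_M)$. Hence every abelian subfield of $\Omega_M^1$ lies in $\Omega_M^0$, and so is unramified outside $S$. It follows that
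\begin{equation}\label{eqn:product}
\Gal(\Omega_M/\Q)=\Gal(\Omega^1_M/\Q)\times\Delta_{F_M}.
\end{equation}

Let $g_1,\dots,g_s\in\prod_MG_{\Omega_M}$. For each $M$ we choose distinct new primes $q_0,\dots,q_s$ as follows.
\begin{enumerate}
\item For $i\geq1$, a Frobenius $\varphi_i$ at $q_i$ agrees with $g_{i,M}$ on the maximal abelian extension of $\Omega_M$ of exponent $p^M$ unramified outside $S\cup Q_M$.
\item A Frobenius at $q_0$ agrees with $\tau$ on $\Omega_M$, and multiplies each $q_i^{1/p^M}$, $i\geq 1$, by one and the same primitive $p^M$-th root of unity.
\end{enumerate}
The second choice is possible because the $q_i$ are unramified in $\Omega_M$.

Adjoin to $F_M$ the fields of degree $p^M$ and conductors $q_0,\dots,q_s$. We call the resulting tower $\T'$ an \emph{enlargement} of $\T$, and mark its objects with a prime. Its ring is
$$\Lambda'=\Lambda[[Y,Z_1,\dots,Z_s]],$$
where $Y$ belongs to $q_0$ and $Z_i$ to $q_i$.

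The primes of $S\cup Q_M$ split in the new fields, so their local complexes are obtained from the old ones by base change. The complex $D_{q_0}$ is acyclic and $P_{q_0}$ is a unit. For $i\geq1$ we can normalize the variables, a generator $\sigma_i$ of tame inertia, and the lift $\varphi_i$, so that they act on $\mathbf T=T\otimes\Lambda'$ by the scalars
$$
\sigma_i=1+Z_i,\qquad \varphi_i=1+w_i=(1+Y)\prod_{l\neq i}(1+Z_l)^{e_{il}}\quad(e_{il}\in\Zp).
$$
Since $q_i\equiv1\bmod p^{2M}$, the complex $D_{q_i}$ is the Koszul complex $[\mathbf T\to\mathbf T^2\to\mathbf T]$ on $Z_i$ and $w_i$. Write $(\sigma_i^*,\varphi_i^*):C'^1\to\mathbf T^2$ for the localization map. It evaluates a cocycle at $\sigma_i$ and at $\varphi_i$. Split the surjection $C'^2\to\bigoplus_{i\geq1} D^2_{q_i}$. The $i$-th of these components of $d'$ is then $w_i\sigma_i^*-Z_i\varphi_i^*$.

We now blow up. Put $\Lambda^\flat=\Lambda[[Y,U_1,\dots,U_s]]$, and embed $\Lambda'$ in it by $Z_i=YU_i$. Then $w_i=Yv_i$ with $v_i\equiv1\bmod(U)$. Let $d^\flat$ be obtained from $d'$ by replacing the above components with
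$$v_i\sigma_i^*-U_i\varphi_i^*,$$
and let $\delta^\flat$ be its vector of signed maximal minors.

\begin{lemma}\label{lemma:descent}
Regard $H^1(C)$ as a submodule of $H^1(C'\otimes_{\Lambda'}\Lambda)$ by inflation.
\begin{enumerate}
\item If $\T$ is good, then so is $\T'$.
\item We have $\delta'=Y^{2s}\delta^\flat$, and $\delta^\flat|_{Y=U=0}\in\Lambda^\times\delta$.
\item For any Euler family we have $\Xi'|_{Z=0}=Y^{2s}\Xi_1$, with $\Xi_1|_{Y=0}\in\Lambda^\times\Xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because $H^2(D_{q_i})=\mathbf T/(w_i,Z_i)$.

The first half of (2) is clear. For the second, $C$ is the mapping fibre of the map from $C'\otimes\Lambda$ to the sum of the quotients of the $D_{q_i}\otimes\Lambda$ by their unramified subcomplexes. Each quotient is $[T\otimes\Lambda\xrightarrow{0}T\otimes\Lambda]$ in degrees $1$ and $2$, and the map is $\sigma_i^*$ in degree $1$. After cancelling the terms $D^2_{q_i}$, the fibre is the two-term complex with differential $d^\flat|_{Y=U=0}$.

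Part (3) follows from the norm relations, since modulo $Z$ we have $P_{q_i}=Y^2$.
\end{proof}

\section{Generic matrices}

\subsection{Choosing the primes}
Fix a tower $\T$ and a point $\eta$. Let $H=H^1(C\otimes\Bbbk)$, which is non-zero. Let $\check H$ be the corresponding space for the dual representation $T_\eta^*(1)$. Classes in either space can be evaluated at any $g\in\prod_MG_{\Omega_M}$. We obtain bilinear forms
$$
b_g:H\times\check H\to\Bbbk,\qquad b_g(y,\check y)=\langle y(g),\check y(g)\rangle .
$$

\begin{lemma}\label{lemma:span}
The forms $b_g$ span the space of all bilinear forms on $H\times\check H$.
\end{lemma}

\begin{proof}
Choose $\gamma\in\Zp^r$ with $u=\eta(\gamma)\neq1$. By \eqref{eqn:product}, $\gamma$ defines a central element of each $\Gal(\Omega_M/\Q)$. It acts on $T_\eta$ by $u$ and on the dual by $u^{-1}$.

Suppose that $y\in H^1(C\otimes\O_\Bbbk)$ vanishes at every $g$. Modulo any fixed power of the uniformizer, $y$ is then inflated from $\Gal(\Omega_M/\Q)$ for almost all $M$, and so is killed by $u-1$. Hence $y=0$ in $H$.

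The span of the evaluation maps in $\Hom(H,T_\eta)$ is stable under $G_\Q$, as one sees by conjugating $g$. It is therefore stable under $\End(T_\eta)$. We have just seen that it has no common kernel, so it is all of $\Hom(H,T_\eta)$. The same applies to $\check H$. Consequently the forms $\langle y(g),\check y(g')\rangle$ span all bilinear forms. Now
$$
(b_{gg'}-b_g-b_{g'})(y,\check y)=\langle y(g),\check y(g')\rangle+\langle y(g'),\check y(g)\rangle .
$$
Conjugating $g$ by $\gamma$ multiplies the two terms on the right by $u$ and $u^{-1}$. These scalars differ, since $u$ is a principal unit and $p$ is odd. So each term lies in the span of the $b_g$.
\end{proof}

We say that the enlargement $\T'$ is \emph{adapted to $\eta$} if $b_{g_1},\dots,b_{g_s}$ span.

\subsection{Versality}\label{sec:versal}
Let $\T'$ be adapted to $\eta$. Let $B$ be the completed local ring at $\ker\eta$ of $\Lambda$, or of $\Lambda_\chi$ if $\eta$ factors through it. Put $B^\flat=B[[Y,U]]$.

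In this subsection we extend scalars to $B[[Y,Z]]$ and replace all complexes by minimal ones. This changes $\delta^\flat$ only by a unit. Let $D=\bigoplus_{v\in S\cup Q}D_v$, which is defined over $B$, and let $\partial:D^1\to D^2$ be its differential. Consider the map over $B^\flat$
$$
\Phi=\bigl(\loc,\ (v_i\sigma_i^*-U_i\varphi_i^*)_i\bigr):C'^1\longrightarrow D^1\oplus\mathbf T^s .
$$
Let $\mathcal G$ be the product of $\GL(C'^1)$ with the group of automorphisms $(y,y')\mapsto(y+\alpha y',\beta y')$ of $D^1\oplus\mathbf T^s$. Let $\mathbf g$ be the universal deformation of the identity of $\mathcal G$, with coordinates $\mathbf t$. The next proposition says that $\Phi$ is a generic matrix up to the action of $\mathcal G$.

\begin{prop}\label{prop:versal}
We have:
\begin{enumerate}
\item $C'^2=D^2\oplus\mathbf T^s$ and $d^\flat=(\partial\oplus1)\circ\Phi$.
\item After subtracting constants in $B$, the entries of $\mathbf g\Phi$ form part of a system of variables for the power series ring $B^\flat[[\mathbf t]]$ over $B[[Y]]$.
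\end{enumerate}
\end{prop}

\begin{proof}
Since $H\neq0$ and the $b_{g_i}$ span, no non-zero class in $\check H$ vanishes at all the $\varphi_i$. So $T_\eta^*(1)$ has no everywhere locally trivial class for the enlarged set of primes. By Poitou--Tate duality, $H^2(C'\otimes\Bbbk)$ maps isomorphically to the sum of the local $H^2$. Minimality now gives (1).

For (2), it suffices to show that the differential of $\mathbf g\Phi$ with respect to $(U,\mathbf t)$ is surjective at the closed point. We check this over $\Bbbk$. There $\Phi$ specializes to $\Phi_0=(\loc,\sigma^*)$, and $\ker\sigma^*=H$. Poitou--Tate duality identifies the cokernel of $\Phi_0$ with $\check H^*$. Under this identification the $i$-th copy of $T_\eta$ maps, up to a non-zero scalar, by $t\mapsto\langle t,\check y(\varphi_i)\rangle$.

The derivatives with respect to $\mathbf t$ span the maps $\Phi_0\circ e+e'\circ\sigma^*$, with $e$ and $e'$ arbitrary. These form exactly the kernel of the surjection
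$$
\Hom\bigl(C'^1\otimes\Bbbk,\ (D^1\oplus\mathbf T^s)\otimes\Bbbk\bigr)\longrightarrow\Hom(H,\check H^*).
$$
The derivative with respect to $U_i$ maps to a non-zero multiple of $b_{g_i}$, and these forms span the target.
\end{proof}

Let $e=1+\operatorname{rank}D^2$, so that $C'^1$ has rank $e+2s$. Let $\vol$ be a generator of $\bigwedge^{2s}(\mathbf T^s)^*$, and trivialize $\det C'^1$.

\begin{cor}\label{cor:versal}
We have:
\begin{enumerate}
\item The $B$-linear map
$$
\Pi:\textstyle\bigwedge^e(D^1)^*\to B[[U]],\qquad \Pi(w)=\Phi^*(w\wedge\vol)|_{Y=0},
$$
is split injective.
\item If $B$ is regular and $H^2(D)$ is torsion with characteristic ideal $(P)$, then $P$ is the greatest common divisor of the coordinates of $\delta^\flat$.
\end{enumerate}
\end{cor}

\begin{proof}
Replacing $\Phi$ by $\mathbf g\Phi$ multiplies $\Phi^*(w\wedge\vol)$ by a unit, and does not change the ideal generated by the coordinates of $\delta^\flat$.

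If $w$ is non-zero over the residue field, then $\Psi^*(w\wedge\vol)$ is a non-zero polynomial in the entries of a generic matrix $\Psi$. By Proposition~\ref{prop:versal}, $\Pi$ is thus injective over the residue field. So finitely many coefficients of $\Pi$ already define a split injection. This proves (1).

The map $B[\Psi]\to B^\flat[[\mathbf t]]$ given by $\Psi\mapsto\mathbf g\Phi$ is flat. It is therefore enough to prove (2) for the minors of $(\partial\oplus1)\Psi$, and we may localize $B$ at a prime of height at most one. Put $\partial$ in Smith normal form. The minors become $P$ times the maximal minors of a generic $n\times(n+1)$ matrix, and these have no common factor.
\end{proof}

\section{Divisibility and integrality}

\subsection{A divisibility with $p$ inverted}

\begin{prop}\label{prop:rational}
Let $\T$ be a good tower of rank at least two, and suppose that $\delta\neq0$ over $\Lambda_\chi$. If $y$ is the limit of an Euler system for $T\otimes R_\chi$, then
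$$P_\chi\,y\in\Lambda_\chi[1/p]\cdot\delta.$$
\end{prop}

\begin{proof}
Since $\delta\neq0$, the kernel of $d$ has rank one. So $P_\chi y=h\delta$ with $h$ in the fraction field of the regular ring $\Lambda_\chi[1/p]$. The augmentation ideal of $\Zp^r$ has height at least two. It therefore suffices to show that $h\in B$, where $B$ is the completion at a maximal ideal not containing the augmentation ideal.

Such a maximal ideal is the kernel of a point $\eta$. Take $\T'$ adapted to $\eta$. By Corollary~\ref{cor:versal}(2), the vector $\delta^\flat/P_\chi$ generates the kernel of $d'$ over $B^\flat$. Hence $P_\chi y'=g\,\delta^\flat$ for some $g\in B^\flat$. Now set $U=0$. By Lemma~\ref{lemma:descent}, the left side is divisible by $Y^{2s}$, while $\delta^\flat$ has non-zero constant term. Thus $Y^{2s}$ divides $g|_{U=0}$. Comparing the coefficients of $Y^{2s}$ gives $P_\chi y\in B\delta$.
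\end{proof}

\subsection{Gauss's lemma}\label{sec:gauss}
Let $\T$ be a basic tower, and let $\eta$ be the point $R[[X]]\to\mathbb F((X))$. The corresponding completion is
$$
B=\Bigl\{\sum_{i\in\Z}r_iX^i: r_i\in R,\ r_i\to0\text{ as }i\to-\infty\Bigr\},
\qquad\text{and so}\qquad B\cap\Lambda[1/p]=\Lambda .
$$
For $\ell\in S-\{p\}$, the eigenvalues of $\Frob_\ell$ on $T_\eta$ are transcendental over $\mathbb F$. Hence $D_\ell\otimes B$ is acyclic. So the complex $D$ of section~\ref{sec:versal} is just the minimal model of $D_p\otimes B$.

Let $e_1,\dots,e_a$ be a basis of $(D^2)^*$. For $c\in(D_p^1)^*$ killing coboundaries, define its \emph{Pl\"ucker vector}
$$
w(c)=\partial^*e_1\wedge\dots\wedge\partial^*e_a\wedge c\in\textstyle\bigwedge^{a+1}(D^1)^* .
$$

\begin{prop}\label{prop:gauss}
Let $\T'$ be adapted to $\eta$, and suppose that $w(c)$ is non-zero at every $\chi$.
\begin{enumerate}
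\item The element $c(\delta')$ is non-zero at every $\chi$.
\item If $h\in\Lambda'[1/p]$ and $h\cdot c(\delta')\in\Lambda'$, then $h_0=h|_{Y=Z=0}$ satisfies
$$h_0\cdot w(c)\in\textstyle\bigwedge^{a+1}(D^1)^*.$$
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition~\ref{prop:versal}(1), $c(\delta^\flat)|_{Y=0}$ is a unit multiple of $\Pi(w(c))$. Since $\Pi$ is split injective, (1) follows.

For (2), the element $h\cdot c(\delta^\flat)$ of $B^\flat[1/p]$ becomes integral on multiplication by $Y^{2s}$, and so is itself integral. Setting $Y=0$ also sets $Z=0$. We find that $\Pi(h_0w(c))\in B[[U]]$. Now apply a left inverse of $\Pi$.
\end{proof}

\part{Modular forms}

\section{The algebraic ideal}

We return to the notation of the introduction and assume \eqref{res}. As $\Tbar$ is odd and $p\neq2$, it is absolutely irreducible. We take $S=\Sigma\cup\{\ell\mid Np\}$ and treat one local factor $R$ of $\O[G]$ at a time. Enlarging $L$ affects none of our statements, and we do so freely.

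\subsection{The local condition at $p$}\label{sec:localp}
For a character $\chi$ of $G$ and $g=f\otimes\chi$, we have $V\otimes\chi=V_g^*(-j)$. Its Tate dual is
$$V_g(j+1)=V_{\bar g}^*(-(k-2-j)).$$

\begin{lemma}\label{lemma:local}
We have $H^0(\Qp,V\otimes\chi)=H^2(\Qp,V\otimes\chi)=0$, and $H^1_f(\Qp,V\otimes\chi)$ is a line in the plane $H^1(\Qp,V\otimes\chi)$. If $L_p(g,s)$ is finite at $j+1$, then this line is the kernel of $\exp^*$.
\end{lemma}

\begin{proof}
By \cite{Sai}, the reciprocal roots of $L_p(g,s)^{-1}$ are the eigenvalues of $\varphi$ on $\mathbf D_{\mathrm{crys}}(V_g)$. They have absolute value at most $p^{(k-1)/2}$. An invariant vector in $V_g(j+1)$ would force $j=k-2$, by Hodge--Tate weights, and then $p^{k-1}$ would be such an eigenvalue. Thus $H^2=0$, and the same argument for $\bar g$ gives $H^0=0$. The remaining claims follow from \cite[\S3.8]{BK}, as the last hypothesis says that $\mathbf D_{\mathrm{crys}}(V_g(j+1))^{\varphi=1}=0$.
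\end{proof}

In particular, a basic tower of type (I) is good. Let $D_p$ be the minimal complex for $\mathrm R\Gamma(\Qp,T\otimes R)$, and let $a$ be the rank of $D_p^2$. Choose $c\in(D^1_p)^*$ which kills coboundaries and, after inverting $p$, induces an isomorphism $H^1/H^1_f\cong R[1/p]$. The complex $D_p$ remains minimal over $B$, so $w(c)$ is defined over $R$. It is non-zero at every $\chi$. Put
\begin{align*}
\cL&=(D_p^1)^*\cap\bigl(\partial^*(D_p^2)^*+Rc\bigr)[1/p],\\
\mathfrak c&=\{u\in R[1/p]: u\cdot w(c)\in\textstyle\bigwedge^{a+1}(D_p^1)^*\}.
\end{align*}
Then $\cL$ has rank $a+1$ at every $\chi$. The module $\mathfrak c\cdot w(c)$ is the saturation, with respect to $p$, of the image of $\bigwedge^{a+1}\cL$ in $\bigwedge^{a+1}(D_p^1)^*$.

\begin{lemma}\label{lemma:sat}
If \eqref{loc} holds, then the image of $\bigwedge^{a+1}\cL$ is saturated.
\end{lemma}

\begin{proof}
The pair $\cL\subset(D^1_p)^*$ is defined over $R_0=\O[G_p]$, and $R$ is free over $R_0$. So we may work over $R_0$. If $G_p=1$ then $\cL$ is a direct summand, and if $a=0$ there is nothing to prove.

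In the remaining case $R_0=\O[[t]]/(\omega_0)$, where $\omega_0=(1+t)^{|G_p|}-1$. Moreover $D_p^0=0$, so that $D^1_p$ has rank $a+2$. The quotient $(D_p^1)^*/\cL$ is $\O$-free and has rank one at every character. Hence the preimage of $\cL$ in $\O[[t]]^{a+2}$ is free, with a basis matrix $\mathsf M$ of determinant $\omega_0$.

The image of $\bigwedge^{a+1}\cL$ is the image modulo $\omega_0$ of the cofactor matrix $\mathsf N$ of $\mathsf M$. Since $\mathsf M^t\mathsf N=\mathsf N\mathsf M^t=\omega_0$, this image is the kernel of $\mathsf M^t$ modulo $\omega_0$, and so is saturated.
\end{proof}

\subsection{The unramified conditions}\label{sec:natural}
Let $C$ be the global complex over $R$, or over the ring $\Lambda$ of a tower, and let $\ell\in S-(\Sigma\cup\{p\})$. Let $J$ be the torsion-free quotient of $H^1(I_\ell,T)=T_{I_\ell}(-1)$, tensored with the coefficient ring. Restriction to inertia gives a map
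$$
\mathrm{res}_\ell:C\to J_\ell=[\,J\xrightarrow{\Frob_\ell-1}J\,]\qquad\text{(in degrees $1$ and $2$)}.
$$
The map $C\to D_p\oplus\bigoplus_\ell J_\ell$ is onto on $H^2$. After adding an acyclic summand to $C$, we may assume that it is onto in degree $2$, and we split it.

The $J_\ell^2$-component of $d$ is $(\Frob_\ell-1)\circ\mathrm{res}_\ell$. Replace it by $\mathrm{res}_\ell:C^1\to J^1_\ell$, for every such $\ell$. Call the new map $d^\natural$, and its vector of minors $\delta^\natural$. Then, up to a unit,
\begin{equation}\label{eqn:natural}
\delta=P^\natural\delta^\natural,\qquad P^\natural=\prod_{\ell\in S-(\Sigma\cup\{p\})}P_\ell .
\end{equation}
Over $R$, the kernel of $d^\natural$ on $C^1\otimes L/\O$ consists of the classes which are unramified at these primes. Indeed $H^1(I_\ell,A)=H^1(I_\ell,T)\otimes L/\O$.

\subsection{Fitting ideals}
Write $\delta_K^\natural$ for the vector $\delta^\natural$ over $R$, and $X_R$ for the $R$-component of $X_K$. We define
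$$
\Ialg=\mathfrak c\cdot c(\delta^\natural_K).
$$
Up to sign, $c(\delta_K^\natural)$ is the wedge product of $\loc_p^*w(c)$ with the components of $d^\natural$ other than the one in $D_p^2$. So $\Ialg$ is an ideal of $R$.

\begin{prop}\label{prop:fitting}
We have $\Fit_R(X_R)\subseteq\Ialg\subseteq\Ann_R(X_R)$. If \eqref{loc} holds, then $\Fit_R(X_R)=\Ialg$.
\end{prop}

\begin{proof}
Write $C^2=W\oplus D_p^2$, so that $W$ has rank $n-a$. The cocycles in $D_p^1\otimes L/\O$ whose class lies in $H^1_f$ are precisely the elements annihilated by $\cL$. Thus Shapiro's lemma and Pontryagin duality give a presentation
$$
W^*\oplus\cL\xrightarrow{\ \alpha\ }(C^1)^*\longrightarrow X_R\longrightarrow0,
\qquad \alpha=(d^\natural)^*+\loc_p^* .
$$
A minor of size $n+1$ uses at least $a+1$ columns from $\cL$. It vanishes if it uses more, because $\cL$ has rank $a+1$ and $R$ is reduced. Hence $\Fit_R(X_R)$ consists of the elements $u\cdot c(\delta_K^\natural)$ for which $u\cdot w(c)$ lies in the image of $\bigwedge^{a+1}\cL$. This gives the first inclusion, and Lemma~\ref{lemma:sat} gives the equality.

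For the second inclusion, let $u\in\mathfrak c$. The map $\alpha$ extends to $W^*\oplus(D^1_p)^*$; let $\alpha_0,\dots,\alpha_n$ be its coordinates. Take the wedge product of a generator of $\det W^*$ with $u\cdot w(c)$, and contract it with $\bigwedge_{l\neq i}\alpha_l$. The result is integral and lies in $(W^*\oplus\cL)[1/p]$, so it lies in $W^*\oplus\cL$. Its image under $\alpha$ is $\pm u\cdot c(\delta_K^\natural)$ times the $i$-th basis vector. Thus $u\cdot c(\delta_K^\natural)$ kills $X_R$.
\end{proof}

\section{$L$-values and Kato's Euler system}

\subsection{Kato's Euler system}\label{sec:kato}

\begin{thm}[Kato]\label{thm:kato}
Let $E$ run over the finite abelian fields in which no prime $\ell\neq p$ dividing $N$ ramifies. There are classes $z_E\in H^1(\Q,T\otimes\O[\Gal(E/\Q)])$, unramified outside $Np$ and the conductor of $E$, with the following properties.
\begin{enumerate}
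\item For $E\subset E'$, the class $z_{E'}$ maps to $(\prod P_\ell)z_E$, where $\ell\neq p$ runs over the primes ramified in $E'$ but not in $E$.
\item There are $\Omega^\pm\in\C^\times$ and a basis $\omega_f$ of $\mathrm{Fil}^0\mathbf D_{\mathrm{dR}}(V)$ such that, for every character $\chi$ of $\Gal(E/\Q)$,
$$
\exp^*(\chi(z_E))=\frac{L_{\{p\},E}(f\otimes\chi,j+1)}{\Omega^{\chi(-1)}}\,\omega_f
\quad\text{in }\mathbf D_{\mathrm{dR}}(V)\otimes\Qpbar .
$$
\end{enumerate}
\end{thm}

\begin{proof}
See \cite[Theorem 12.5 and 13.9--13.14]{Kato} for $E\subset\Q(\mu_{p^\infty})$, and \cite[\S3]{Nak} for general tame conductor. We take the classes attached to generators of $T^\pm$. Their integrality uses \eqref{res}.
\end{proof}

Let $\chi$ have order prime to $p$ and cut out the field $E$. Let $z_\chi$ be the $\chi$-component of $(z_{E\Q_n})_n$. Write $\mathbf H^i$ for the Iwasawa cohomology of $T\otimes\chi$ over $\Q_\infty$ with ramification in $S$. Let $\mathbf H^2_0\subset \mathbf H^2$ be the kernel of localization at $S-\{p\}$. The module $\mathbf H^2$ is torsion \cite[Theorem 12.4]{Kato}, and the main conjecture in \eqref{mc} is the equality
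$$\chr(\mathbf H^1/\langle z_\chi\rangle)=\chr(\mathbf H_0^2)$$
of \cite[Conjecture 12.10]{Kato}. Over $\Q_\infty$, the vector $\delta$ is a basis of $\mathbf H^1$ multiplied by a generator of $\chr(\mathbf H^2)=P_\chi\chr(\mathbf H^2_0)$. So the conjecture says that $P_\chi z_\chi$ is a unit multiple of $\delta$.

\subsection{Divisibility of $L$-values}
Let $x\in\mathfrak D_K$, and consider auxiliary fields $F$ in which $p$ splits. If $F$ has conductor $\n$, then the Gauss element
$$
\gamma_F=\sum_{b\in(\Z/\n)^\times}e^{2\pi ib/\n}\sigma_b
$$
has coefficients in $\O_F\subset\Zp$. Its augmentation is $\pm1$, so it is a unit of $\Zp[\Delta_F]$. By Shimura's rationality theorem \cite{Shi}, the coefficients of $\chi(x\Theta_F)$ therefore lie in a finite extension of $\Qp$ independent of $F$. After enlarging $L$, the elements $\Xi_F=x\Theta_F\in R[\Delta_F]$ form an Euler family on these fields.

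\begin{prop}\label{prop:analytic}
Let $\T'$ be an enlargement of a basic tower of type \emph{(I)}, such that $c(\delta')$ is non-zero at every $\chi$. Then
$$P^\natural\,\Xi'\in\Lambda'[1/p]\cdot c(\delta').$$
\end{prop}

\begin{proof}
Fix $\chi$, put $g=f\otimes\chi$, and work over $\Lambda'_\chi[1/p]$. Suppose first that $L_p(g,s)$ is finite at $j+1$, and let $y'$ be the limit of Kato's Euler system for $g$. As $p$ splits in the tower, neither the Euler factor at $p$ nor the map $\exp^*$ varies. By Lemma~\ref{lemma:local} and Theorem~\ref{thm:kato}, $P^\natural\Xi'$ is a constant multiple of $P_\chi c(y')$. The result then follows from Proposition~\ref{prop:rational}.

Now suppose that there is a pole. Then $j+1\leq(k-1)/2$, so $L_p(\bar g,s)$ is finite at $k-1-j$. We mark with a check the objects attached to the Tate dual of $T\otimes\Lambda'_\chi$. The tower is good for this representation too. Let $\check y'$ be the limit of Kato's Euler system for $\bar g$. We claim that
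\begin{itemize}
\item[(a)] $P^\natural\Xi'$ is a multiple of $P_\chi\,\check c(\check y')$;
\item[(b)] $c(\delta')/P_\chi$ and $\check c(\check\delta')/\check P_\chi$ generate the same ideal.
\end{itemize}
By (b) we have $\check\delta'\neq0$. So Proposition~\ref{prop:rational} shows that the ideal in (b) contains $\check c(\check y')$, and (a) finishes the proof.

For (a), let $g$ have level $N_g$ and character $\varepsilon_g$. If $\psi$ is a character of $\Delta_F$ whose conductor is the conductor $\n$ of $F$, then the functional equation reads
$$
L(g\otimes\psi,j+1)=C_g\cdot\psi\bigl(\varepsilon_g(\n)\,\n^{k-2j-3}\,\sigma_{N_g}\gamma_F^2\bigr)\cdot L(\bar g\otimes\psi^{-1},k-1-j),
$$
with $C_g$ independent of $F$ and $\psi$. The elements in parentheses are integral, and so have a limit. We thus obtain the identity required for (a) at every finite order character which is non-trivial in each variable. Such characters are Zariski dense.

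For (b), apply section~\ref{sec:natural} to $T\otimes\chi$ at all primes of $S-\{p\}$. It shows that $c(\delta')/P_\chi$ is the determinant of the square matrix $(d^\natural,c\circ\loc_p)$. Take an arc $\Lambda'_\chi[1/p]\to\Bbbk[[t]]$, centred at a closed point where all $D_q$ with $q\in Q'$ are acyclic. This excludes only a locus of codimension two.

Modulo $t^e$, the kernel of our matrix is the Selmer group which is unramified away from $p$ and has the condition $H^1_f(\Qp,V\otimes\chi)\otimes\Bbbk[t]/(t^e)$ at $p$. The kernel of the checked matrix is the dual Selmer group. In the Greenberg--Wiles formula, $p$ contributes $e$, the infinite place contributes $-e$, and every other place contributes $0$. So the two kernels have the same dimension for every $e$. Hence the two determinants vanish to the same order along every such arc, and therefore have the same divisor.
\end{proof}

\subsection{Mazur--Tate elements}
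For a cusp form $g=\sum b_rq^r$, put
\begin{align*}
\lambda(g;a,m)&=2\pi i\int_\infty^{-a/m}g(z)(mz+a)^j\,dz\\
&=\frac{j!\,m^j}{(-2\pi i)^j}\sum_r b_r\,e^{-2\pi iar/m}\,r^{-s}\Big|_{s=j+1}.
\end{align*}
Let $\lambda^\pm(g;a,m)=\lambda(g;a,m)\pm\lambda(g;-a,m)$. Let $\Omega_f^\pm$ be any periods for which all $\lambda^\pm(f;a,m)/\Omega_f^\pm$ lie in $\O$, for instance the cohomological ones. Set $\phi=\lambda^+/\Omega_f^++\lambda^-/\Omega_f^-$. As in \cite{EPW},
$$
\theta_{p^n}=\sum_{a\in(\Z/p^n)^\times}\phi(f;a,p^n)\,\sigma_a^{-1}.
$$

\begin{prop}\label{prop:MT}
For $K=\Q(\mu_{p^n})$ we have $\theta_{p^n}\in\Ian_K$.
\end{prop}

\begin{proof}
Let $F$ be an auxiliary field of conductor $\n$ in which $p$ splits, and put $f_\n=\sum_{(r,\n)=1}a_rq^r$. This is an $\O$-linear combination of the forms $f(dz)$ with $d\mid\n^2$, and $\lambda(f(dz);a,m)=d^{-j-1}\lambda(f;da,m)$. Hence
$$
\theta_F=\sum_{a\in(\Z/p^n)^\times}\ \sum_{b\in(\Z/\n)^\times}\phi(f_\n;\,a\n+bp^n,\,p^n\n)\,(\sigma_a,\sigma_b)^{-1}
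$$
lies in $\O[G\times\Delta_F]$. Write $g_\chi(r)=\sum_a\chi^{-1}(a)e^{-2\pi iar/p^n}$. Since $\psi(-1)=\psi(p)=1$ for every character $\psi$ of $\Delta_F$, the number $\chi\psi(\theta_F)$ is the value at $s=j+1$ of
$$
\frac{2\,j!\,(p^n\n)^j}{(-2\pi i)^j\,\Omega_f^{\chi(-1)}}\cdot\psi^{-1}(\gamma_F)\cdot\Bigl(\sum_{i\geq0}a_{p^i}\,g_\chi(p^i)\,p^{-is}\Bigr)\cdot L_{\{p\},F}(f\otimes\chi\psi,s).
$$
For $i\geq n$, the sum $g_\chi(p^i)$ vanishes if $\chi\neq1$ and is constant if $\chi=1$. In either case the series in parentheses is $L_p(f\otimes\chi,s)$ times a polynomial in $p^{-s}$, and it does not depend on $F$ or $\psi$.

Thus there is a single $x\in\C[G]$ such that, for every $F$, the element $\theta_F$ is a multiple of $x\Theta_F$ by a unit of $\Zp[\Delta_F]$. It follows that $x\in\mathfrak D_K$, and taking $F=\Q$ gives $\theta_{p^n}=x\Theta_\Q$.
\end{proof}

\section{The main results}

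\subsection{The inclusion}

\begin{thm}\label{thm:inclusion}
The $R$-component of $\Ian_K$ is contained in $\Ialg\otimes\Zpbar$.
\end{thm}

\begin{proof}
Let $x\in\mathfrak D_K$ and $\Xi_F=x\Theta_F$. Take a basic tower $\T$ of type (I), and an enlargement $\T'$ as in Proposition~\ref{prop:gauss}. By part (1) of that proposition and Proposition~\ref{prop:analytic},
$$P^\natural\,\Xi'=h\cdot c(\delta')\qquad\text{with }h\in\Lambda'[1/p].$$
The left side is integral, because $x\in\mathfrak D_K$. So by Proposition~\ref{prop:gauss}(2), the coordinates of $h_0\cdot w(c)$ lie in $B\cap\Lambda[1/p]=\Lambda$. In particular $h_0(0)\in\mathfrak c$.

By Lemma~\ref{lemma:descent}, $P^\natural\Xi$ is a unit multiple of $h_0\cdot c(\delta)$. Now $P^\natural$ is not a zero divisor in $\Lambda=R[[X]]$. So \eqref{eqn:natural} shows that $\Xi$ is a unit multiple of $h_0\cdot c(\delta^\natural)$. Setting $X=0$ gives $x\Theta_\Q\in\mathfrak c\cdot c(\delta_K^\natural)$.
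\end{proof}

Together with Proposition~\ref{prop:fitting}, this proves parts (1) and (2) of Theorem A.

\begin{proof}[Proof of Corollary B]
For $K=\Q(\mu_{p^n})$ the group $G_p$ is cyclic. So \eqref{loc} can fail only if some twist $\Tbar\otimes\omega^i$ has, over $\Qp$, both a trivial subrepresentation and the quotient $\omega$. This is the excluded case. Now apply Theorem A(2) and Proposition~\ref{prop:MT}, and descend from $\Zpbar$ by faithful flatness.
\end{proof}

\begin{remark}\label{rmk:sharp}
Here is the obstruction in the excluded case. Let $E$ be an elliptic curve with good reduction at $p\geq5$, with $E[p]$ irreducible, with $a_p=1$, and with a point of order $p$ over $\Qp$. Take $K=\Q(\mu_{p^2})$.

The group $E(K_p)\otimes\Zp$ is the direct sum of the formal group and $\Z/p$. The norm map on the formal group is not onto \cite[\S4]{Maz}. So every norm from $K_p$ lies in $pE(\Qp)$, and by duality $H^1(\Qp,E)[p]$ dies over $K_p$. Therefore the mod $p$ Selmer group over $\Q$ with no condition at $p$ embeds in $\Sel(K)^G$. By the Greenberg--Wiles formula it has dimension at least two. Hence the augmentation of $\Fit(X_K)$ lies in $p^2\Zp$.

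On the other hand, the Hecke relations show that $\theta_{p^2}$ has augmentation
$$\bigl(a_p(a_p-2)-(p-1)\bigr)\theta_1=-p\,\theta_1.$$
So $\theta_{p^2}\notin\Fit(X_K)$ for any such curve with $L(E,1)/\Omega^+_f$ a $p$-adic unit. This situation does not appear to be excluded by the hypotheses stated in \cite{BH}.
\end{remark}

\subsection{The equality}
From now on we assume that no prime of $\Sigma$ divides $N$. Put $K_\infty=K\Q_\infty$, and let $R_\infty$ be the local factor of $\O[[\Gal(K_\infty/\Q)]]$ above $R$.

\begin{prop}\label{prop:equivariant}
We have $z_{K_\infty}=h\cdot\delta^\natural_{K_\infty}$ for some $h\in R_\infty$. If \eqref{mc} holds, then $h$ is a unit.
\end{prop}

\begin{proof}
Apply Part 1 to $K_\infty$, with a basic tower of type (II). Now $\Frob_p$ also has transcendental eigenvalues at the point $\eta$ of section~\ref{sec:gauss}. So the minimal model of $D_p\otimes B$ is $B^2$, placed in degree $1$. Choose $c_1\in(D_p^1)^*$, killing coboundaries, which is part of a basis of the dual of this $B^2$. Then $w(c_1)=c_1$. Let $\T'$ be adapted to $\eta$, and let $z'$ be the limit of the classes $z_{K_\infty F}$.

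By Theorem~\ref{thm:kato}(1), the $\chi$-component of $P^\natural z_{K_\infty F}$ is $P_\chi$ times an Euler system for $T\otimes R_{\infty,\chi}$. (Here $P_{\ell,\chi}=1$ if $\chi$ is ramified at $\ell\in\Sigma$.) Propositions~\ref{prop:gauss}(1) and~\ref{prop:rational} give $P^\natural z'=h'\delta'$ with $h'\in\Lambda'[1/p]$. Since $c_1(z')$ is integral, Proposition~\ref{prop:gauss}(2) shows that $h'_0\in\Lambda$. By Lemma~\ref{lemma:descent} and \eqref{eqn:natural}, the limit $z$ over the basic tower lies in $\Lambda\delta^\natural$. Setting $X=0$ proves the first claim.

Let $\chi$ be the character of order prime to $p$ belonging to $R$. By section~\ref{sec:kato}, \eqref{mc} says that $h$ becomes a unit under the associated local homomorphism $R_\infty\to\O[[\Gal(\Q_\infty/\Q)]]$. So $h$ is a unit.
\end{proof}

\begin{proof}[Proof of Theorem A(3)]
By \eqref{nopole}, Lemma~\ref{lemma:local} and Theorem~\ref{thm:kato}(2), there is $x_0\in\C[G]$ such that
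$$c(z_{KF})=x_0\Theta_F\quad\text{in }R[\Delta_F]$$
for every auxiliary field $F$ in which $p$ splits.

Let $u\in\mathfrak c$. The local complex of $KF$ at $p$ is $D_p\otimes\O[\Delta_F]$, so $u\cdot c(\delta^\natural_{KF})$ is integral. The first claim of Proposition~\ref{prop:equivariant}, applied to $KF$, gives $z_{KF}\in R[\Delta_F]\,\delta^\natural_{KF}$. Hence $ux_0\Theta_F$ is integral for all $F$, that is, $ux_0\in\mathfrak D_K$.

Under \eqref{mc}, the class $z_K$ is a unit multiple of $\delta^\natural_K$. So $ux_0\Theta_\Q$ is a unit multiple of $u\cdot c(\delta_K^\natural)$. This shows that $\Ialg\subseteq\Ian_K$, and we conclude by Theorem~\ref{thm:inclusion} and Proposition~\ref{prop:fitting}.
\end{proof}

\begin{proof}[Proof of Corollary C]
Take $T=T_pE$ and $K=\Q_n$. The hypothesis on Tamagawa numbers identifies $\Sel(K)$ with the classical Selmer group. Since $E[p]$ is irreducible over $\Qp$, the conditions \eqref{res} and \eqref{loc} hold, and $D_p$ is concentrated in degree $1$. By local duality, $\cL=\mathfrak c\cdot c$ is then the group of points of the formal group over $\Q_{n,p}$.

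By Propositions~\ref{prop:fitting} and~\ref{prop:equivariant}, the Fitting ideal consists of the equivariant pairings of these points with $z_K$. By \cite[\S8]{Kob}, and by \cite{Spr} when $a_p\neq0$, the module of points has two generators whose pairings with $z_K$ are $\theta_{\Q_n}$ and $\nu(\theta_{\Q_{n-1}})$ up to units. The ideal they generate is stable under $\sigma\mapsto\sigma^{-1}$ by the functional equation, so the choice of convention for the Galois action is immaterial.
\end{proof}

\end{document}
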